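\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mydef}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\bar\partial}
\newcommand{\bt}{{\bf t}}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\re}{Re}

\title{Inversion and a quantized Plancherel formula for the zero-energy nonlinear Fourier transform in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which real potentials are recovered by zero-energy inverse scattering in two dimensions. No $L^p$ potential with $-\Delta+q\ge0$ has an exceptional point. For nonnegative operators the scattering transform is invertible at the scale-invariant regularity, and its range is an explicit weighted $L^2$ space. For potentials of arbitrary sign in a weighted $L^p$ space, the exceptional set has measure zero, and it is finite exactly when the scattering data have finite norm. The Plancherel identity then holds up to a defect $8\pi N$, where the integer $N$ vanishes if and only if $-\Delta+q\geq 0$. Every positive $N$ is attained by a smooth compactly supported potential that has no exceptional points and shares its transform with a subcritical potential.
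\end{abstract}

\section{Introduction}

Throughout, potentials are real, $1<p<2$, $1/\tilde p=1/p-1/2$, and points of the plane are written as complex numbers. For $q\in L^p(\R^2)$ and $k\in\C\setminus\{0\}$, Faddeev's solution \cite{faddeev} is specified by
\begin{equation}\label{eq:schro}
(-\Delta+q)\psi=0,\qquad \mu-1\in W^{1,\tilde p}(\R^2),\qquad \mu(x,k)=e^{-ikx}\psi(x,k).
\end{equation}
It exists and is unique unless some solution $h\ne0$ has $e^{-ikx}h\in W^{1,\tilde p}$. Such $k$ are called exceptional, and we write $\E$ for the set of them. Put $e_k(x)=e^{i(kx+\bar k\bar x)}$. For integrable $q$ and $k\notin\E$, the scattering transform $\bt=\mathcal Tq$ is
\begin{equation}\label{eq:scat}
\bt(k)=\int e_k\,q\,\mu\,dx,\qquad s(k)=\frac{\bt(k)}{4\pi\bar k}.
\end{equation}
In the opposite direction, given $s\in L^2(\C)$, one solves
\begin{equation}\label{eq:dbar}
\db_k\mu=s\,e_{-k}\,\bar\mu,\qquad \mu(x,\cdot)-1\in L^4(\C),
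\end{equation}
and sets
\begin{equation}\label{eq:Q}
\mathcal Q\bt=\lim_{R\to\infty}\frac{4i}{\pi}\,\db_x\int_{|k|<R}s(k)\,e_{-k}(x)\,\overline{\mu(x,k)}\,dk .
\end{equation}
Here $dx$ and $dk$ are Lebesgue measure; line elements will be written $\dd x$, $\dd k$. This pair of maps was introduced by Boiti, Leon, Manna and Pempinelli \cite{blmp} to linearize the Novikov--Veselov equation.

What is known about $\mathcal T$ depends on the following division, due to Murata \cite{murata}.

\begin{mydef}
We call $q$ \emph{nonnegative} if $\int|\nabla\chi|^2+q\chi^2\ge0$ for all real $\chi\in C_c^\infty$, and \emph{supercritical} otherwise. A nonnegative $q$ is \emph{subcritical} if $-\Delta+q$ has a positive Green's function, and \emph{critical} if it does not.
\end{mydef}

Thus ``nonnegative'' always refers to the operator. Let $L^p_\rho=\langle x\rangle^{-\rho}L^p$. Nachman \cite{nachman} showed that critical potentials in $L^p_\rho$ have no exceptional points, and Lassas, Mueller and Siltanen \cite{lms} proved $\mathcal Q\mathcal Tq=q$ for a class of smooth, compactly supported ones. Music \cite{music} excluded exceptional points for subcritical $q\in L^p_\rho$ with $\rho>2/p'$. He also proved $\mathcal Q\mathcal Tq=q$ for nonnegative $q\in W^{2,p}_\rho$ with $\rho>1$. Music and Perry \cite{mp} used these results to solve the Novikov--Veselov equation. Our first result removes the weight entirely.

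\begin{thm}\label{thm:noexc}
A nonnegative potential $q\in L^p(\R^2)$ has no exceptional points.
\end{thm}

The proofs in \cite{nachman,music} apply a Liouville theorem whose coefficient is the logarithmic gradient of a positive solution. That coefficient has to be in $L^2$, which can fail when $q$ is not integrable. We use an a priori estimate and a continuity argument instead.

For the inversion theorem, define
\begin{align*}
\mathcal P&=\{\Delta\phi+|\nabla\phi|^2:\ \phi\text{ real},\ \nabla\phi\in L^2\},\\
\mathcal D&=\{\bt:\ \bt/\bar k\in L^2,\ \bt(-k)=\overline{\bt(k)}\}.
\end{align*}
We metrize these by $\|\nabla\phi_1-\nabla\phi_2\|_2$ and $\|(\bt_1-\bt_2)/\bar k\|_2$. For $q\in\mathcal P$ we write $\int q=\|\nabla\phi\|_2^2$; this is the usual integral when $q\in L^1$. Perry \cite{perry} used the Miura map $\nabla\phi\mapsto q$ to pass to the Davey--Stewartson transform, for which Nachman, Regev and Tataru \cite{nrt} later proved a Plancherel theorem on $L^2$. Recently Nachman, Perry and Tataru \cite{npt} solved the Novikov--Veselov equation on $\mathcal P$ by way of the modified equation. They showed that $\mathcal P$ is exactly the set of nonnegative potentials in $\dot H^{-1}+L^1$, and that the Miura map has a continuous inverse.

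\begin{thm}\label{thm:inv}
Every nonnegative $q\in L^1\cap L^p$ belongs to $\mathcal P$. The transform \eqref{eq:scat} on these potentials extends uniquely to a homeomorphism $\mathcal T:\mathcal P\to\mathcal D$, and
\begin{equation}\label{eq:planch}
\frac1{4\pi^2}\int\frac{|\bt(k)|^2}{|k|^2}\,dk=\int q .
\end{equation}
For every $\bt\in\mathcal D$ the limit \eqref{eq:Q} exists in $\dot H^{-1}+L^1$, and $\mathcal Q=\mathcal T^{-1}$. In particular, a potential $q\in L^1\cap L^p$ satisfies $\mathcal Q\mathcal Tq=q$ if and only if it is nonnegative.
\end{thm}

The hard estimates behind this theorem are those of \cite{nrt}. What we add is the identification with Faddeev's transform, the range, and the convergence of \eqref{eq:Q}.

The Miura map does not reach supercritical potentials. For these, Music, Perry and Siltanen \cite{mps} and Lakshtanov and Vainberg \cite{lv} found curves of exceptional points when $q$ is a small perturbation of a critical potential. The next theorem, which is our main result, assumes neither a sign nor smallness.

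\begin{thm}\label{thm:main}
Let $q\in L^p_\rho(\R^2)$ with $\rho>2/p'$. Then $\E$ has measure zero, and $\bt/\bar k\in L^2$ if and only if $\E$ is finite. In that case
\begin{equation}\label{eq:defect}
\frac1{4\pi^2}\int\frac{|\bt(k)|^2}{|k|^2}\,dk=\int q\,dx+8\pi N
\end{equation}
for an integer $N\ge\frac12\#\E$. The following are equivalent:
\begin{enumerate}
\item[(a)] $q$ is nonnegative;
\item[(b)] $\bt/\bar k\in L^2$ and $\mathcal Q\mathcal Tq=q$;
\item[(c)] the Plancherel identity \eqref{eq:planch} holds;
\item[(d)] $\E$ is empty, and no nonzero solution of $(-\Delta+q)h=0$ tends to zero at infinity.
\end{enumerate}
\end{thm}

So a supercritical potential without a decaying solution always has exceptional points. One might hope to drop this proviso, or to invert $\mathcal T$ whenever $\E$ is empty. Taimanov and Tsarev \cite{tt} constructed rational potentials with $\bt=0$, which rules this out for polynomial decay. We show that even compact support does not help.

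\begin{thm}\label{thm:example}
For every integer $N\ge1$ there are radial $q_0,q_1\in C_c^\infty(\R^2)$, with $q_0$ subcritical and $q_1$ supercritical, such that neither has an exceptional point, $\mathcal Tq_0=\mathcal Tq_1$, and $\int q_1=\int q_0-8\pi N$.
\end{thm}

We do not know whether the weight in Theorem \ref{thm:main} can be removed, and we do not address which additional data would determine a supercritical potential.

Section 2 collects the tools. Theorems \ref{thm:noexc}, \ref{thm:inv}, \ref{thm:main} and \ref{thm:example} are proved in Sections 3, 4, 5 and 6, respectively.

\section{Preliminaries}

We write $(f,g)=\int fg\,dx$, without conjugation. A nonnegative $q\in L^p$ has a positive solution $e^\phi$ \cite[Theorem 2.12]{cfks}, and then $q=\Delta\phi+|\nabla\phi|^2$. Whenever $q$ has this form,
\begin{equation}\label{eq:ground}
\int|\nabla\chi|^2+(q,\chi^2)=\int|\nabla\chi-\chi\nabla\phi|^2\qquad\text{for real }\chi\in C_c^\infty .
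\end{equation}

\begin{lem}\label{lem:vekua}
\begin{enumerate}
\item[(i)] \cite{vekua} If $\db w=fw$ on a disc and $f\in L^r$, $r>2$, then $w=e^\omega F$ with $F$ holomorphic and the H\"older norm of $\omega$ bounded by $C\|f\|_r$. Hence, unless $w\equiv0$, near each point $w\sim c(z-z_0)^n$ with $c\ne0$ and $n\ge0$, and the argument principle applies to $w$.
\item[(ii)] \cite[Corollary 3.11]{bu} If $w\in L^r(\C)$, $2\le r<\infty$, and $\db w=aw+b\bar w$ with $a,b\in L^2(\C)$, then $w=0$.
\end{enumerate}
\end{lem}

The following is taken from \cite[Theorems 1.2 and 2.3, and Section 4]{nrt}. The equations in $k$ pass from Schwartz potentials to $L^2$ by the continuity of $v\mapsto m_j$ proved there.

\begin{thm}[Nachman, Regev, Tataru]\label{thm:nrt}
For $v\in L^2(\C)$ there are unique functions $m_j(x,k)$ with $m_1-1,m_2\in L^4(\C^2)$ such that, for almost every $k$,
\[\db_xm_1=vm_2,\qquad(\partial_x+ik)m_2=\bar vm_1 .\]
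The map $f\mapsto\frac1{\pi i}\int e_k\bar f m_1\,dx$ extends boundedly to $L^2$; let $\mathcal Sv$ be its value at $f=v$. Then $\mathcal S$ is a norm-preserving $C^1$ diffeomorphism of $L^2$, with $\mathcal S^{-1}=\mathcal S$ and $\mathcal S'(0)f=\frac1{\pi i}\int e_k\bar f\,dx$. Moreover
\[\db_k(m_1\pm m_2)=\pm(\mathcal Sv)\,e_{-k}\,\overline{(m_1\pm m_2)},\]
and the function $m_1$ belonging to $\mathcal Sv$ is that of $v$ with the variables exchanged.
\end{thm}

Faddeev's Green's function is $G_k(x)=\frac1{2\pi}\re E_1(-ikx)$, where $E_1$ is the exponential integral; see \cite{siltanen}. It is real, and $G_{-k}(x)=G_k(-x)$. Put $g_k=e^{-ikx}G_k$, $G_0=-\frac1{2\pi}\log|x|$ and $\ell(k)=(\log|k|+\gamma)/2\pi$, with $\gamma$ Euler's constant. For $0<\epsilon<1$,
\begin{equation}\label{eq:green}
\partial_kG_k=-\frac{e^{ikx}}{4\pi k},\qquad|g_k|\le\frac C{|kx|},\qquad|g_k+\ell(k)-G_0|\le C_\epsilon|kx|^\epsilon .
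\end{equation}
The same letters denote the convolution operators. By \cite{nachman}, $g_k$ maps $L^p$ to $W^{1,\tilde p}$ and inverts $-4\db(\partial+ik)$. The operator $g_kq$ is compact on $L^\infty$, depends continuously on $k\neq0$ and $q\in L^p$, and has norm at most $C|k|^{-2/p'}\|q\|_p$. Problem \eqref{eq:schro} is equivalent to $(I+g_kq)\mu=1$, and any continuous solution of $4\db(\partial+ik)\mu=q\mu$ with limit $1$ at infinity satisfies this equation. In particular $\E$ is bounded and closed in $\C\setminus\{0\}$, and $\mu\to1$ uniformly as $k\to\infty$.

We need the $\db$-equations for finite rank perturbations of $q\in L^p_\rho$, $\rho>2/p'$. Fix $\beta\in(0,1)$ with $\langle x\rangle^{3\beta}q\in L^1\cap L^p$. Let $X$ be the space of continuous $h$ with $\langle x\rangle^{-\beta}h\to0$, in the weighted supremum norm, and let $Y=\langle x\rangle^{-2\beta}(L^1\cap L^p)$. Both $g_k$ and $G_0$ are compact from $Y$ to $X$. For real $f_j,f_j^*\in C_c^\infty$ put
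\[Vh=qh+\sum_{j=1}^n(f_j^*,h)f_j,\qquad V_k=e^{-ikx}Ve^{ikx}.\]
The operator $I+G_kV$ on $e^{ikx}X$ is similar to $I+g_kV_k$ on $X$. It has index zero and commutes with complex conjugation. We call $k$ \emph{regular} if it is invertible; for $V=q$ this means $k\notin\E$. Let $V^t$ be the transpose of $V$. The map $h^*\mapsto(V^th^*,\cdot)$ embeds the kernel of $I+G_{-k}V^t$ in the annihilator of the range of $I+G_kV$. By symmetry, the kernels of these two operators have equal dimension.

For regular $k$ define
\begin{gather*}
\psi^V=(I+G_kV)^{-1}e^{ikx},\quad\psi^*=(I+G_{-k}V^t)^{-1}e^{-ikx},\quad R_k=(I+G_kV)^{-1}G_k,\\
\tau^V=(e^{-ikx},V\psi^V),\qquad\bt^V=(e^{i\bar k\bar x},V\psi^V)=4\pi\bar k\,s^V .
\end{gather*}
We omit the superscript when $V=q$. Thus $\tau=\int q\mu\,dx$, which tends to $\int q$ as $k\to\infty$.

\begin{lem}\label{lem:dbar}
Let $f\in C_c^\infty$ be real. On the regular set, $\psi^V$, $\tau^V$ and $R_kf$ are $C^1$ in $k$, and
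\begin{gather}
\db_k\psi^V=s^V\overline{\psi^V},\qquad\db_k(\tau^V/k)=4\pi|s^V|^2,\label{eq:dpsi}\\
(e^{-ikx},f-VR_kf)=(\psi^*,f),\qquad\db_kR_kf=-\frac{\overline{(\psi^*,f)\,\psi^V}}{4\pi\bar k}.\label{eq:dR}
\end{gather}
For $V=q$ we also have $\tau(-k)=\tau(k)$ and $\bt(-k)=\overline{\bt(k)}$.
\end{lem}

\begin{proof}
The derivatives $\partial_kg_k=-ixg_k-1/(4\pi k)$ and $\db_kg_k=-e_{-k}/(4\pi\bar k)$ are jointly continuous, and bounded in $x$ locally uniformly in $k$. Hence $g_kV_k$ is a $C^1$ family on $X$. Multiplication by $e^{ikx}$ commutes with $\db_k$, and $\db_kG_k$ is the rank one operator $F\mapsto-(4\pi\bar k)^{-1}(e^{i\bar k\bar x},F)\,\overline{e^{ikx}}$. Since $(I+G_kV)^{-1}\overline{e^{ikx}}=\overline{\psi^V}$, differentiation gives the first equation in \eqref{eq:dpsi}. Pairing it with $V^te^{-ikx}$ gives the second.

Let $F=f-VR_kf$, so that $R_kf=G_kF$. Substituting $e^{-ikx}=\psi^*+G_{-k}V^t\psi^*$ yields $(e^{-ikx},F)=(\psi^*,F+VG_kF)=(\psi^*,f)$. As $F$ is real, differentiating $(I+G_kV)R_kf=G_kf$ completes the proof of \eqref{eq:dR}.

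For $V=q$ we have $\psi^*=\psi(\cdot,-k)$. The same substitution and its conjugate give $\tau(k)=(q\psi^*,e^{ikx})$ and $\bt(k)=(q\overline{\psi^*},e^{ikx})$, which are the two symmetries.
\end{proof}

By truncating $q$, we see that $\db_k\psi=s\bar\psi$ (weakly) and the symmetry of $\bt$ remain true off $\E\cup(-\E)$ for all $q\in L^1\cap L^p$.

\section{Absence of exceptional points}

Fix a nonnegative $q\in L^p$ and $k\ne0$. For $0\le\theta\le1$ the potential $\theta q$ is again nonnegative. Let $e^\phi$ be a positive solution for it and put $u=\partial\phi$. All constants and limits in the next two lemmas are uniform in $\theta$.

\begin{lem}\label{lem:u}
For all $x$ and $r>0$,
\[\|u\|_{L^{\tilde p}(B(x,1))}\le C,\qquad\int_{B(x,r)}|u|\le Cr^{1+1/p'} .\]
Moreover $\|u\|_{L^2(B(x,1))}\to0$ as $x\to\infty$.
\end{lem}

\begin{proof}
The first bound follows from Harnack's inequality and the interior $W^{2,p}$ estimate for $e^\phi$. It implies the second for $r\le1$. By \eqref{eq:ground},
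\begin{equation}\label{eq:cacc}
\|\chi\nabla\phi\|_2\le2\|\nabla\chi\|_2+(|q|,\chi^2)^{1/2}.
\end{equation}
A standard cutoff gives $\|u\|_{L^2(B(x,r))}\le Cr^{1/p'}$ for $r\ge1$, which proves the second bound. For the last claim, choose $\chi=1$ on the unit disc with $\|\nabla\chi\|_2$ as small as we like, and translate it to infinity.
\end{proof}

Following Nachman \cite{nachman}, we attach to a real solution $h$ for $\theta q$ the functions
\[\nu=e^{-ikx}h,\qquad w[h]=e^{-ikx}(\partial h-uh)=(\partial+ik-u)\nu .\]
Since $\theta q=4(\db u+|u|^2)$, the function $w=w[h]$ satisfies $\db w=-u\,e_{-k}\bar w$. Thus $\db w=fw$ with $|f|\le|u|$.

\begin{lem}\label{lem:apriori}
Suppose that $\nu-\frac12(c+\bar c\,e_{-k})\in W^{1,\tilde p}$ for a constant $c\ne0$. Then $w[h]$ has no zeros, and $\|\nu\|_\infty\le C|c|$.
\end{lem}

\begin{proof}
The function $\nu$ is bounded, and $(\partial+ik)\nu-ikc/2\in L^{\tilde p}$. By Lemma \ref{lem:u}, $w\to ikc/2$ in $L^2$ on unit discs moving to infinity. By Lemma \ref{lem:vekua}(i), $w$ is uniformly continuous, so the convergence is uniform. The argument principle shows that $w$ has no zeros.

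Hence $\log w$ is bounded and $\db\log w=f$. Lemma \ref{lem:u} and a dyadic decomposition show that $\frac1\pi\int\big(\frac1{x-z}+\frac1z\big)f(z)\,dz$ is globally H\"older continuous with exponent $1/p'$. It differs from $\log w$ by an entire function of sublinear growth, that is, by a constant. Applying Morrey's lemma to $\phi$ as well, we get
\begin{equation}\label{eq:holder}
|\log w(x)-\log w(y)|+|\phi(x)-\phi(y)|\le C|x-y|^{1/p'} .
\end{equation}
The real function $e^{-\phi}h$ satisfies $\partial(e^{-\phi}h)=e^{-\phi}e^{ikx}w$. It tends to zero along the ray $x+\sigma i\bar k/|k|$, $\sigma>0$. Integrating along that ray and using \eqref{eq:holder},
\begin{equation}\label{eq:nuw}
|\nu(x)|\le2|w(x)|\int_0^\infty e^{-|k|\sigma+C\sigma^{1/p'}}d\sigma\le C|w(x)| .
\end{equation}

Let $\varrho$ be a standard mollifier at scale $\delta\le1$, and put
\[\tilde w=\varrho*(\partial+ik)\nu=\varrho*(w+u\nu).\]
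Then $4\db\tilde w=\varrho*(\theta q\nu)$. By \eqref{eq:holder} and \eqref{eq:nuw},
\[|\tilde w/w-1|\le C\delta^{1/p'}+C\varrho*|u|,\qquad|\db\tilde w|\le C|w|\,(\varrho*|q|).\]
Choose $\delta$, and then $R$ by Lemma \ref{lem:u}, so that $|\tilde w/w-1|\le\frac12$ for $|x|\ge R$. Let $\chi$ be smooth, zero for $|x|\le R$ and one for $|x|\ge R+1$. The function $\Lambda=\log w+\chi\log(\tilde w/w)$ satisfies
\[\db\Lambda=(1-\chi)f+\chi\,\db\tilde w/\tilde w+\db\chi\,\log(\tilde w/w).\]
The right side is bounded by a constant in $L^p\cap L^{\tilde p}$, so its Cauchy transform is bounded by a constant and vanishes at infinity. Since $\Lambda$ tends to a logarithm of $ikc/2$, we obtain $|w|\le C|c|$. Now apply \eqref{eq:nuw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noexc}]
Suppose $k$ is exceptional for $q$, and let $\theta_*>0$ be the least $\theta\geq0$ such that $k$ is exceptional for $\theta q$. For $\theta<\theta_*$, apply Lemma \ref{lem:apriori} to the real and imaginary parts of Faddeev's solution. This gives $\|\mu_\theta\|_\infty\le C$. By compactness of $g_kq$, a subsequence converges as $\theta\uparrow\theta_*$. So \eqref{eq:schro} has a solution $\psi$ for $\theta_*q$.

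Let $h$ be any real solution for $\theta_*q$ with $e^{-ikx}h\in W^{1,\tilde p}$, and fix $x_0$. By Lemma \ref{lem:apriori}, the real-linear map $c\mapsto w[\re(c\psi)](x_0)$ is injective on $\C$, hence onto. Choose $c$ so that $w[\re(c\psi)-h](x_0)=0$. The same lemma forces $c=0$, and therefore $w[h](x_0)=0$.

As $x_0$ is arbitrary, $h$ is a multiple of $e^\phi$. But $h$ decays exponentially along a ray, while $|\phi(x)-\phi(0)|\le C|x|^{1/p'}$. So $h=0$. The space of exceptional solutions is closed under conjugation, so it is trivial. This contradicts the choice of $\theta_*$.
\end{proof}

\section{Inversion of the scattering transform}

By \eqref{eq:ground}, every element of $\mathcal P$ is nonnegative. Also, $q$ determines $\nabla\phi$, as was shown in \cite{npt}. Indeed, if $\phi_1$ and $\phi_2$ give the same $q$, then
\[\Delta(\phi_1-\phi_2)=-\nabla(\phi_1+\phi_2)\cdot\nabla(\phi_1-\phi_2),\]
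and Lemma \ref{lem:vekua}(ii) applies to $\partial(\phi_1-\phi_2)$. We write $v=\db\phi$, so that
\[q=4(\partial v+|v|^2)=4(\db\bar v+|v|^2).\]
The next lemma represents Faddeev's solution as the sum of the two components of a Dirac system. A similar device is used for conductivities in \cite{ap}.

\begin{lem}\label{lem:ident}
If $q\in L^1\cap L^p$ is nonnegative, then $q\in\mathcal P$, and $\mu=m_1+m_2$ and $s=\mathcal Sv$ almost everywhere.
\end{lem}

\begin{proof}
Let $e^\phi$ be a positive solution. In \eqref{eq:cacc} take cutoffs $\chi\uparrow1$ with $\|\nabla\chi\|_2\to0$. This gives $\nabla\phi\in L^2$.

Fix $k$ for which $m_1-1,m_2\in L^4$ solve the system in Theorem \ref{thm:nrt}. The functions $\Psi_j=e^{ikx}m_j$ satisfy $\db\Psi_1=v\Psi_2$ and $\partial\Psi_2=\bar v\Psi_1$. Since $v\in W^{1,p}_{\rm loc}$, they lie in $W^{1,\tilde p}_{\rm loc}$, and
\[\Delta(\Psi_1+\Psi_2)=4\partial(v\Psi_2)+4\db(\bar v\Psi_1)=q(\Psi_1+\Psi_2).\]
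Interior estimates on unit discs show that $m_1+m_2\to1$ as $x\to\infty$. By Theorem \ref{thm:noexc}, $m_1+m_2=\mu$. Comparing the two $\db_k$-equations gives $(s-\mathcal Sv)\bar\mu=0$, and so $s=\mathcal Sv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Define $\mathcal Tq=4\pi\bar k\,\mathcal Sv$ on $\mathcal P$. This is continuous, and it extends \eqref{eq:scat} by Lemma \ref{lem:ident}. The extension is unique because the potentials with $\phi\in C_c^\infty$ are dense. Identity \eqref{eq:planch} is the equality $4\|\mathcal Sv\|_2^2=\|\nabla\phi\|_2^2$.

To find the range, consider the closed real subspaces
\[\mathcal G=\{\db\phi\in L^2:\phi\text{ real}\},\qquad\mathcal H=\{s:4\pi\bar ks\in\mathcal D\}\]
of $L^2$. By Lemma \ref{lem:dbar} and density, $\mathcal S(\mathcal G)\subset\mathcal H$. We have $4\pi\bar k\,\mathcal S'(0)\db\phi=\int e_k\Delta\phi\,dx$, so $\mathcal S'(0)$ maps $\mathcal G$ onto $\mathcal H$. For $v\in\mathcal G$, the operators $\mathcal S'(\theta v):\mathcal G\to\mathcal H$, $0\le\theta\le1$, form a norm-continuous family and are bounded below. By the method of continuity they are all onto. The inverse function theorem now shows that $\mathcal S(\mathcal G)$ is open in $\mathcal H$. It is also closed, since $\mathcal S$ is a homeomorphism of $L^2$. Hence $\mathcal T:\mathcal P\to\mathcal D$ is a homeomorphism.

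Finally let $\bt=\mathcal Tq$ with $q\in\mathcal P$. By Theorem \ref{thm:nrt} and Lemma \ref{lem:vekua}(ii), $m_1+m_2$ is the unique solution of \eqref{eq:dbar} for almost every $x$. Put
\[B_j^R(x)=\frac i\pi\int_{|k|<R}s\,e_{-k}\,\overline{m_j}\,dk .\]
From $\db_x(e_{-k}\overline{m_2})=v\,e_{-k}\overline{m_1}$ we get $\db B_2^R=vB_1^R$. The expression under the limit in \eqref{eq:Q} is therefore $4\db B_1^R+4vB_1^R$. By the $L^2$ bound in Theorem \ref{thm:nrt}, applied to $s$, we have $\overline{B_1^R}\to\mathcal Ss=v$ in $L^2$. The limit is thus $4\db\bar v+4|v|^2=q$, in $\dot H^{-1}+L^1$.

The last assertion follows, because $\mathcal Q$ maps $\mathcal D$ into $\mathcal P$.
\end{proof}

\section{Behavior of the transform near $k=0$ and near exceptional points}

In this section $q\in L^p_\rho$, $\rho>2/p'$, has arbitrary sign. We reduce the problem near each singular point to a real matrix $M(k)$ whose derivative $\partial_kM$ has rank one, and we compute the leading term of $\det M$. Equations in $k$ for Fredholm determinants go back at least to R.~G.~Novikov \cite{novikov}. The matrix $M$ is of the kind that appears in the Moutard transforms in the spectral variable of Grinevich and Novikov \cite{gn}.

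The first lemma extends Lemma \ref{lem:vekua}(i) to the singularity that occurs at $k=0$.

\begin{lem}\label{lem:origin}
Let $\db a=\sigma\bar a$ in a punctured disc about $0$, where $a=O(|k|^\epsilon)$ and
\[\sigma=\lambda(|k|)/\bar k+O(|k|^{\epsilon-1}),\qquad\lambda(r)=O(1/|\log r|).\]
Then either $a\equiv0$, or $a\sim ck^n$ with $c\ne0$ and $n\ge1$.
\end{lem}

\begin{proof}
Let $\omega$ be the Cauchy transform of $\sigma\bar a/a$, restricted to a small disc. Then $\nabla\omega\in L^2$ and $\omega=O(\log\log(1/|k|))$. So $ae^{-\omega}$ is holomorphic and vanishes at $0$. If $a\not\equiv0$, we may absorb a holomorphic function into $\omega$ and write $a=k^ne^\omega$ near $0$, with $n\ge1$. In polar coordinates $k=re^{i\vartheta}$,
\[\db\omega=\sigma e^{-2in\vartheta}e^{\bar\omega-\omega}.\]
Since $\nabla\omega\in L^2$ and $k\,\db\omega\to0$, interior estimates on annuli show that the oscillation of $\omega$ on $|k|=r$ tends to zero.

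Let $\omega_r$ be the mean of $\omega$ on that circle. Then $r\,d\omega_r/dr$ is the mean of $2\bar k\,\db\omega$. As $e^{-2in\vartheta}$ has mean zero,
\[\Big|r\frac{d\omega_r}{dr}\Big|\le C|\lambda(r)|\,\|\partial_\vartheta\omega\|_{L^2(d\vartheta)}+Cr^\epsilon .\]
By Cauchy--Schwarz this is integrable against $dr/r$. So $\omega$ has a limit at $0$.
\end{proof}

Let $Z$ be the space of real solutions of $(-\Delta+q)h=0$ that tend to zero at infinity. For $F\in Y$ we have $G_0F=-\frac1{2\pi}\log|x|\int F+o(1)$. Together with Liouville's theorem, this shows that $Z$ consists of the real $h\in X$ with $h=-G_0(qh)$ and $\int qh=0$. In particular $Z$ has finite dimension. Take a basis $h_1,\dots,h_n$, choose $f_j=f_j^*$ with $(f_i,h_j)=\delta_{ij}$, and form $V$.

\begin{lem}\label{lem:small}
All small $k\ne0$ are regular for this $V$. There are a real solution $h_0\ne0$ for $q$ with $(f_j,h_0)=0$ for all $j$, a pair $(y_0,\tau_0)\in\R^2\setminus\{0\}$, and $\epsilon>0$ such that, with $d=y_0-\tau_0\ell(k)$,
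\begin{gather*}
e^{-ikx}\psi^V=h_0/d+O(|k|^\epsilon),\qquad e^{-ikx}R_kf_j=h_j+O(|k|^\epsilon)\qquad\text{in }X,\\
\bt^V=\tau_0/d+O(|k|^\epsilon),\qquad\tau^V=\tau_0/d+O(|k|^\epsilon).
\end{gather*}
\end{lem}

When $Z=0$ this is the small-$k$ formula of \cite{music}, here without a sign condition.

\begin{proof}
Define $T_k:X\oplus\C\to X$ by
\[T_k(h,y)=h+(g_k+\ell)V_kh-y,\qquad T_0(h,y)=h+G_0Vh-y,\]
where $g_k+\ell$ denotes convolution with that function. These operators have index one. By \eqref{eq:green}, $\|T_k-T_0\|=O(|k|^\epsilon)$ for $\epsilon<\beta$.

If $h=y-G_0F$ and $h'=y'-G_0F'$ with $F,F'\in Y$, then
\begin{equation}\label{eq:greenid}
(h,F')-(h',F)=y\int F'-y'\int F .
\end{equation}
Let $(h,y)\in\ker T_0$. Taking $h'=h_j$ in \eqref{eq:greenid} gives $(f_j,h)=0$, so $Vh=qh$. If in addition $y=\int qh=0$, then $h$ is a combination of the $h_j$, and so $h=0$. Thus $(h,y)\mapsto(y,\int qh)$ is injective on $\ker T_0$. By \eqref{eq:greenid}, any two vectors in its image are proportional. Hence $T_0$ is onto, and its kernel is spanned by a real pair $(h_0,y_0)$. Put $\tau_0=\int qh_0$.

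For small $k$, $T_k$ has a uniformly bounded right inverse, and its kernel is spanned by a pair $(h^k,y^k)=(h_0,y_0)+O(|k|^\epsilon)$. Now
\[(I+g_kV_k)h=T_k(h,y)+y-\ell\int V_kh .\]
So $(I+g_kV_k)h^k$ is a constant $d+O(|k|^\epsilon|\ell|)$, and $|d|$ is bounded below for small $k$. It follows that $I+g_kV_k$ is onto, that its inverse has norm $O(|\ell|)$, and that $e^{-ikx}\psi^V$ is $h^k$ divided by this constant. After decreasing $\epsilon$, we obtain the formulas for $\psi^V$, $\bt^V$ and $\tau^V$.

Lastly, $V_kh_j-e^{-ikx}f_j=qh_j+O(|k|)$ in $Y$, and $\int qh_j=0$. Hence
\[(I+g_kV_k)h_j-g_k(e^{-ikx}f_j)=O(|k|^\epsilon).\]
Applying the inverse and decreasing $\epsilon$ again gives the formula for $R_kf_j$.
\end{proof}

The integrality of $N$ comes from the following fact about Cauchy determinants.

\begin{lem}\label{lem:cauchy}
For $1\le i,j\le n$, let $\alpha_i,\alpha_j'>0$ be such that every $\alpha_i+\alpha_j'$ is an integer, and let $c_i,c_j'\in\C$. Assume that the $c_i$ belonging to any one value of $\alpha_i$ are linearly independent over $\R$, and likewise for the $c_j'$. Then
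\[P(\kappa)=\det\Big[2\re\frac{c_ic_j'\,\kappa^{\alpha_i+\alpha_j'}}{\alpha_i+\alpha_j'}\Big]\]
is a nonzero homogeneous polynomial in $\kappa,\bar\kappa$ of degree $m=\sum\alpha_i+\sum\alpha_j'$. If $\alpha_i=\alpha_i'$ are integers and $P=c|\kappa|^m$, then $4$ divides $m$.
\end{lem}

\begin{proof}
Each exponent occurs singly or as a pair. The $(i,j)$ entry has the form
\[(\xi_i\xi_j'\kappa^{\alpha_i+\alpha_j'}+\eta_i\eta_j'\bar\kappa^{\alpha_i+\alpha_j'})/(\alpha_i+\alpha_j'),\]
with $(\xi_i,\eta_i)=(c_i,\bar c_i)$, and similarly with primes. Invertible row and column operations turn the vectors $(\xi,\eta)$ of each pair into $(1,0)$ and $(0,1)$.

Expand the determinant as a sum of products of a holomorphic minor, with rows $I$ and columns $J$, and the complementary antiholomorphic minor. A term vanishes unless $I$ and $J$ contain the first and omit the second member of every pair. In that case, by Cauchy's formula, it is a nonzero multiple of $\kappa^e\bar\kappa^{m-e}$, where $e=\sum_I\alpha_i+\sum_J\alpha_j'$.

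Such $I,J$ of equal size exist, since each family has at most $n/2$ pairs. Exactly one choice maximizes $e$: take the common size as large as possible, and use the largest single exponents. Hence $P\ne0$.

If $\alpha_i=\alpha_i'$, the maximal $e$ is twice the sum of the distinct exponents. If also $P=c|\kappa|^m$, then $m=2e$.
\end{proof}

We now set up the reduction at a point $k_0\in\E\cup\{0\}$. For $k_0=0$ we use the $V$ of Lemma \ref{lem:small}. For $k_0\ne0$, take real bases $h_j$ of $\ker(I+G_{k_0}q)$ and $h_j^*$ of $\ker(I+G_{-k_0}q)$, and choose $f_j,f_j^*$ with $(f_i^*,h_j)=(f_i,h_j^*)=\delta_{ij}$. If $(I+G_{k_0}V)h=0$, pairing with $qh_j^*$ gives $(f_j^*,h)=0$. Then $h$ is a combination of the $h_j$, and so $h=0$. Thus $k_0$ is regular for $V$, and $R_{k_0}f_j=h_j$.

In both cases $s^V\in L^2$ near $k_0$, and $(k-k_0)\tau^V/k\to0$ as $k\to k_0$. Define
\[M_{ij}=\delta_{ij}-(f_i^*,R_kf_j),\qquad a_i=(f_i^*,\psi^V),\qquad b_j=(f_j,\psi^*).\]
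The matrix $M$ is real, and by \eqref{eq:dR},
\begin{equation}\label{eq:M}
\partial_kM=\frac{ab^T}{4\pi k},\qquad M(k)\to0\quad\text{as }k\to k_0 .
\end{equation}
Since $I+G_kq=(I+G_kV)\big(I-\sum_j(f_j^*,\cdot)R_kf_j\big)$, a nonzero $k$ near $k_0$ is exceptional exactly when $\det M=0$. Otherwise $\psi=\psi^V+\sum_j(M^{-1}a)_jR_kf_j$, and \eqref{eq:dR} gives $\tau=\tau^V-b^TM^{-1}a$. Combining this with \eqref{eq:M} and \eqref{eq:dpsi}, we have off $\E$
\begin{equation}\label{eq:logdet}
\frac\tau k=\frac{\tau^V}k-4\pi\,\partial_k\log|\det M|,\qquad\partial_k\db_k\log|\det M|=|s^V|^2-|s|^2 .
\end{equation}

\begin{lem}\label{lem:local}
The set $\E$ has measure zero. If $k_0\in\E\cup\{0\}$ and $s\in L^2$ near $k_0$, then $k_0$ is isolated in $\E\cup\{0\}$ and
\begin{equation}\label{eq:residue}
\lim_{r\to0}\frac1{2\pi i}\oint_{|k-k_0|=r}\frac\tau k\,\dd k=-2\pi\,m(k_0).
\end{equation}
For $k_0\ne0$, $m(k_0)$ is a positive even integer. The number $m(0)$ is a nonnegative multiple of $4$, and it vanishes if and only if $Z=0$.
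\end{lem}

\begin{proof}
If the $a_i$ or the $b_j$ are linearly dependent over $\R$ near $k_0$, then \eqref{eq:M} gives $\det M\equiv0$ there. Suppose they are independent.

Real combinations of the $a_i$ satisfy $\db a=s^V\bar a$. Those of the $b_j$ satisfy an equation of the same kind, by Lemma \ref{lem:dbar} for $V^t$. When $k_0=0$, we have $b(k)=a(-k)$ and $a=O(|k|^\epsilon)$. By Lemma \ref{lem:vekua}(i) or Lemma \ref{lem:origin}, every nonzero real combination has a leading term. Choose real bases adapted to the order of vanishing; this multiplies $\det M$ by a nonzero constant. Then
\begin{equation}\label{eq:lead}
a_i\sim c_i(k-k_0)^{n_i},\qquad b_j\sim c_j'(k-k_0)^{n_j'},
\end{equation}
and the coefficients belonging to one order are independent over $\R$.

For $k_0\ne0$ put $\alpha_i=n_i+\frac12$ and $\alpha_j'=n_j'+\frac12$. For $k_0=0$ we may take $n_i'=n_i\ge1$, and we put $\alpha_i=\alpha_i'=n_i$. Integrate \eqref{eq:M} along rays from $k_0$, absorbing a constant into the $c_j'$. We obtain
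\begin{equation}\label{eq:blowup}
r^{-m}\det M(k_0+r\kappa)\to P(\kappa)\quad\text{in }C^1_{\rm loc}(\C\setminus\{0\})\text{ as }r\to0,
\end{equation}
with $P\ne0$ and $m$ as in Lemma \ref{lem:cauchy}. If $n=0$, then $P=1$ and $m=0$.

So each point of $\E$ is either an interior point or a point where $\E$ has Lebesgue density zero. Suppose the interior were nonempty. Since it is bounded, some disc contained in it would touch its boundary at a point $k_0\ne0$. That point would lie in $\E$ and be of neither kind. Hence the interior is empty, and $\E$ is null by Lebesgue's density theorem. It also follows that the dependent case never occurs, even at $k_0=0$.

Now let $s\in L^2$ near $k_0$. By \eqref{eq:logdet} and \eqref{eq:blowup}, $\log|P|$ is harmonic where $P\ne0$. By homogeneity, $\log|P(e^{i\vartheta})|$ is then affine in $\vartheta$ on each interval where it is finite. An affine function cannot tend to $-\infty$ at a finite endpoint. So $P$ has no zeros on the circle, and by periodicity $P=c|\kappa|^m$.

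Thus $k_0$ is isolated, and \eqref{eq:residue} with $m(k_0)=m$ follows from \eqref{eq:logdet} and \eqref{eq:blowup}. The degree $m$ is even because $P$ is a polynomial, and it is positive exactly when $n>0$. For $k_0=0$ it is divisible by $4$, by Lemma \ref{lem:cauchy}.
\end{proof}

The converse is proved by a rescaling argument in the manner of Zalcman \cite{zalcman}.

\begin{lem}\label{lem:converse}
If $k_0$ is isolated in $\E\cup\{0\}$, then $s\in L^2$ near $k_0$.
\end{lem}

\begin{proof}
Let $U=\log|\det M|$. By \eqref{eq:logdet}, \eqref{eq:dpsi} and Stokes' theorem on annuli, it suffices to show that $|k-k_0||\nabla U|$ is bounded near $k_0$. Suppose that it tends to infinity along $k_l'\to k_0$. Let $k_l$ maximize
\[\big(\tfrac12|k_l'-k_0|-|k-k_l'|\big)\,|\nabla U(k)|\]
over the disc where the first factor is nonnegative. Put $r_l=|k_l-k_0|$, $\delta_l=1/|\nabla U(k_l)|$ and $k=k_l+\delta_l\kappa$. Then $\delta_l/r_l\to0$ and $|\nabla_\kappa U|=1$ at $\kappa=0$. On any compact set of $\kappa$, we have $|\nabla_\kappa U|\le2$ for large $l$.

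Let $A$ be a real combination of the $a_i$, or of the $b_j$. By \eqref{eq:lead},
\[\sup_{B(k_l,r_l/2)}|A|\le C\sup_{B(k_l,r_l/4)}|A|,\]
uniformly in $A$ and $l$. On the larger disc the coefficient in the equation for $A$ is $O(1/r_l)$. So $A=e^\omega F$ there, with $F$ holomorphic and $|\omega|\le C$. Hadamard's three circles theorem gives constants $C,D$ such that
\[\sup_{|\kappa|<R}|A|\le CR^D\sup_{|\kappa|<1}|A|,\qquad1\le R\le r_l/(4\delta_l).\]

Choose bases of the two real spans that are orthonormal in $L^2(|\kappa|<2)$ with its real inner product. In the variable $\kappa$ the coefficients tend to zero. Along a subsequence, therefore, the bases converge locally uniformly to two orthonormal systems of holomorphic polynomials.

By \eqref{eq:M}, up to constant invertible real factors on either side, $M$ now equals $C_l+H_l(\kappa)$. Here $C_l$ is constant, $H_l(0)=0$, and $H_l\to H$ in $C^1_{\rm loc}$. Moreover $\partial H=\hat a\hat b^T$, where each of the polynomial vectors $\hat a,\hat b$ has components independent over $\R$. Rotating the bases and passing to a subsequence, we may assume that $C_l$ is diagonal, with entries converging in $[0,\infty]$. Divide by the entries that tend to infinity. The determinant then converges in $C^1_{\rm loc}$ to the polynomial
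\[\hat P=\det(\hat C+\hat H),\]
where $\hat C+\hat H$ is the limit of the remaining principal block.

In bases adapted to degree, the top homogeneous part of $\hat P$ is a determinant as in Lemma \ref{lem:cauchy}, with exponents equal to the degrees plus $\frac12$. So $\hat P\not\equiv0$. The bounds on $\nabla_\kappa U$ now show that $\hat P$ has no zeros and is not constant. By \eqref{eq:logdet}, $\Delta U\le4|s^V|^2$ with $s^V\in L^2$, so $\log|\hat P|$ is superharmonic on $\C$. This is impossible, because the circular means of $\log|\hat P|$ tend to $+\infty$ for a nonconstant polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:local}, $\E$ is null. If $s\in L^2$, then the compact set $\E\cup\{0\}$ is discrete, hence finite.

Conversely, let $\E$ be finite. By Lemma \ref{lem:converse}, \eqref{eq:residue} holds at each point of $\E\cup\{0\}$. Integrate $\db_k(\tau/k)=4\pi|s|^2$ over a large disc with small discs about these points removed. Since $\tau\to\int q$ at infinity, we find
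\[4\int|s|^2\,dk=\int q\,dx+2\pi\sum_{k_0\in\E\cup\{0\}}m(k_0).\]
This is \eqref{eq:defect} with $N=\frac14\sum m(k_0)$. The set $\E$ is symmetric and $\tau$ is even, so $m(-k_0)=m(k_0)$. By Lemma \ref{lem:local}, $N$ is an integer and $N\ge\frac12\#\E$. Also $N=0$ if and only if $\E=\emptyset$ and $Z=0$. Thus (c) and (d) are equivalent.

By Theorem \ref{thm:inv}, (a) and (b) are equivalent and imply (c). It remains to derive (a) from (d). Under (d), Lemma \ref{lem:small} applies with $V=q$. Suppose $h_0(x)=0$ at some $x$. Then $\mu(x,k)=O(|k|^\epsilon)$. The function $\mu(x,\cdot)$ solves $\db_k\mu=se_{-k}\bar\mu$ on $\C\setminus\{0\}$ and tends to $1$ at infinity. By Lemma \ref{lem:origin}, its winding number on small circles is positive. Its winding number on large circles is zero, contradicting the argument principle. Hence $h_0$ has one sign, and $q$ is nonnegative by \eqref{eq:ground}.
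\end{proof}

\section{Supercritical potentials without exceptional points}

We use the double Moutard transformation, which Taimanov and Tsarev \cite{tt} applied to the zero potential. We start instead from a subcritical potential, chosen so that the result is both smooth and compactly supported. Put
\[\Omega(f,g)=(f\partial g-g\partial f)\,\dd x-(f\db g-g\db f)\,\dd\bar x .\]
This form is closed when $f$ and $g$ solve the same Schr\"odinger equation. It satisfies $\Omega(hf,hg)=h^2\Omega(f,g)$ and $\overline{\Omega(f,g)}=-\Omega(\bar f,\bar g)$.

\begin{lem}[Moutard]\label{lem:moutard}
Let $f,g$ be solutions for a possibly complex potential $q$, with $f$ nowhere zero. If $\dd A=\Omega(f,g)$, then $A/f$ is a solution for $q-2\Delta\log f$.
\end{lem}

\begin{proof}
We have $f^{-2}\partial A=\partial(g/f)$ and $f^{-2}\db A=-\db(g/f)$. Hence $\nabla\cdot(f^{-2}\nabla A)=0$. This says that $A/f$ is a solution for $f\Delta(1/f)=q-2\Delta\log f$.
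\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $b=b(r)$, $r=|x|$, be a smooth positive radial function. Take it nondecreasing in $r$, nonconstant, and equal to $1$ for $r\ge1$. Define
\begin{gather*}
q_0=\frac{\Delta b+2Nb'/r}b,\qquad W=r^{2N}+2N\int_r^\infty(1-b(\sigma)^2)\,\sigma^{2N-1}d\sigma,\\
q_1=q_0-2\Delta\log W .
\end{gather*}
The function $W$ is smooth and positive, and equals $r^{2N}$ for $r\ge1$. So $q_0,q_1\in C_c^\infty$ and $\int q_1=\int q_0-8\pi N$. Since $(-\Delta+q_0)b=2Nb'/r\ge0$, the function $b$ is a positive supersolution that is not a solution. Hence $q_0$ is subcritical, and it has no exceptional points. The function $\omega=x^Nb$ is a solution for $q_0$, and $\Omega(\bar\omega,\omega)=b^2\,\dd(r^{2N})=\dd W$.

Let $\psi$ be a solution for $q_0$. Take primitives $\dd A=\Omega(\omega,\psi)$ and $\dd B=\Omega(\bar\omega,\psi)$, and put
\[\psi_1=\psi+(\bar\omega A-\omega B)/W .\]
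We claim that $\psi_1$ is a solution for $q_1$. For $x\ne0$, Lemma \ref{lem:moutard} shows that $A/\omega$ and $W/\omega$ are solutions for $q_0-2\Delta\log\omega$. Using the identity $\psi\,\dd W+\bar\omega\,\dd A-\omega\,\dd B=0$, we compute
\[\dd(W\psi_1/\omega)=W\,\dd(\psi/\omega)+A\,\dd(\bar\omega/\omega)=\omega^{-2}\Omega(W,A)=\Omega(W/\omega,A/\omega).\]
A second application of the lemma, with $f=W/\omega$, proves the claim for $x\ne0$. It holds at $0$ by continuity.

Now let $\psi$ be Faddeev's solution for $q_0$, so that $|\psi|+|\nabla\psi|\le C|e^{ikx}|$. Fix a direction $\zeta$ with $\re(ik\zeta)<0$, and obtain $A$ and $B$ by integrating from infinity along the ray $\Gamma_x=x+\R_+\zeta$. Then
\begin{equation}\label{eq:ray}
\psi_1(x)=\psi(x)-\frac1{W(x)}\int_{\Gamma_x}\Omega(F_x,\psi),\qquad F_x(y)=\overline{\omega(x)}\,\omega(y)-\omega(x)\,\overline{\omega(y)} .
\end{equation}
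Here $F_x(x)=0$ and $|\nabla F_x(y)|\le C\langle x\rangle^N\langle y\rangle^{N-1}$. The integral is therefore $O(\langle x\rangle^{2N-1}|e^{ikx}|)$, locally uniformly in $k\ne0$. It follows that $e^{-ikx}\psi_1\to1$ as $x\to\infty$. So $\psi_1$ is Faddeev's solution for $q_1$ whenever $k$ is not exceptional for $q_1$. Moreover the function $\tau$ of $q_1$ is locally bounded on $\C\setminus\{0\}$.

For $k$ in a small disc we may keep $\zeta$ fixed. Then \eqref{eq:ray} is a linear operation on $\psi$ that does not depend on $k$. It commutes with conjugation, because $\overline{F_x}=-F_x$. Hence $\psi_1$ satisfies the same equation $\db_k\psi_1=s\overline{\psi_1}$ as $\psi$. Therefore $\mathcal Tq_1=\mathcal Tq_0$ off the exceptional set of $q_1$, which is null.

In particular $s\in L^2$. At an exceptional point of $q_1$, the limit \eqref{eq:residue} would be nonzero, contradicting the local boundedness of $\tau$. So $q_1$ has no exceptional points. Finally, \eqref{eq:planch} holds for $q_0$ and hence fails for $q_1$. By Theorem \ref{thm:main}, $q_1$ is supercritical.
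\end{proof}

\end{document}
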